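\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\mean}{mean}

\begin{document}
\title[Puiseux exponents and $\delta$-constant adjacencies]
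{An almost linear bound for Puiseux exponents of plane curves
and $\delta$-constant adjacencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a reduced complex plane curve of degree $d$ and geometric genus $g$,
the characteristic exponents of the branches and the orders of tangency between smooth
branches are $O_\eps(d^{\eps}(d+g))$ for every $\eps>0$, whatever the other singular
points are. This is optimal up to the factor $d^\eps$. We deduce almost linear bounds for
log discrepancies in polynomial $\delta$-constant deformations, and for the order of a
weak focus of a Li\'enard system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is motivated by the problem of deciding which singularities appear in
$\delta$-constant deformations of a plane branch, that is, in deformations of its
parametrization.

Fern\'andez de Bobadilla, Pe Pereira and Popescu-Pampu studied in \cite{FPP} the
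deformations which \emph{fix the free points}. If $E$ and $F$ are the prime divisors
associated with the generic and with the special branch, a $\delta$-constant deformation of
this kind amounts to a Nash adjacency $\overline N_F\subsetneq\overline N_E$. By
\cite{ELM} it forces the inequality $a_E<a_F$ between log discrepancies, which is
sharpened in \cite{FPP}. For a branch with characteristic sequence
$(\beta_0,\dots,\beta_h)$, the log discrepancy of the last divisor of its minimal embedded
resolution is $\beta_0+\beta_h$.

In most deformations the free points move, and then this argument gives nothing. The expected
substitute is the semicontinuity of Orevkov's $\overline M$-number \cite{Ore}, the
codimension of the equisingularity stratum (see \cite{Bor}, \cite{BL}). It is open already for
the deformations
\begin{equation}\label{eq:wedge}
 \big(s^p x(t/s),\ s^q y(t/s)\big)
\end{equation}
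of $(t^p,t^q)$, where $x$ and $y$ are monic polynomials of coprime degrees $p<q$. There
it predicts that the last characteristic exponent of a singular point of the curve
$(x(t),y(t))$ is $O(q)$. The inequalities obtained from the Bogomolov--Miyaoka--Yau
inequality \cite{BZ} and from signatures \cite{Bor} contain the number of nodes of the curve as
an error term. This number is in general of order $pq$, and as far as we know all the published
general bounds are quadratic.

We prove that the predicted exponent is the right one, for arbitrary plane curves. Let
$(\calC,O)$ be a reduced singular germ, and let $y_1,\dots,y_m$ be its Newton--Puiseux
roots, in coordinates in which the $y$-axis is transversal to it. We define:
\[
 \beta(\calC,O):=\sum_{i=1}^m\ \max_{j\ne i}\ \ord_x(y_i-y_j).
\]
This is a topological invariant. It is equal to $\beta_h$ for a branch and to $k+1$ for the
singularity $A_k$, and it does not decrease when branches are added. Our main result is the
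following:

\begin{theo}\label{theo:main}
For every $\eps>0$ there is a constant $c_\eps$ with the following property. Let
$\calC\subset\mathbb P^2_\CC$ be a reduced curve of degree $d$, and let $g$ be the sum of
the geometric genera of its components. Then, at every singular point $O$,
\[
 \beta(\calC,O)\le c_\eps\, d^{\eps}\,(d+g).
\]
\end{theo}

For instance, two smooth branches of rational curves of degree $d$ either coincide or have
intersection number at most $d^{1+o(1)}$, while B\'ezout's theorem allows $d^2$. There are
curves of degree $d$ with an $A_k$ point with $k$ of order $d^2$ \cite{GN}. The theorem
says that they must pay for it with genus $d^{2-o(1)}$. In Section \ref{sec:ex} we show that
the factor $d+g$ is optimal, and that $d^\eps$ cannot be replaced by a constant, even
when $g=0$.

For adjacencies we obtain:

\begin{cor}\label{cor:wedge}
Let $\alpha(t,s)$ be a convergent wedge in $\CC^2$ which is polynomial of degree at most
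$q$ in $t$. Let $E$ be the last divisor of the minimal embedded resolution of the branch
parametrized by a generic arc $\alpha(\cdot,s)$. Then $a_E\le c_\eps q^{1+\eps}$. In
particular, for the deformations \eqref{eq:wedge} one has $a_E\le c_\eps a_F^{1+\eps}$,
whether or not the free points move.
\end{cor}

The same question arises in the local form of Hilbert's 16th problem for Li\'enard systems.
There the computations of Christopher and Lynch \cite{CL} suggest linear growth, and the
upper bound of \cite{BZ} is quadratic.

\begin{cor}\label{cor:lienard}
Let $F=O(x^2)$ and $G=x^2/2+O(x^3)$ be real polynomials of degree at most $n$. If the
origin is not a center of $\dot x=y-F(x)$, $\dot y=-G'(x)$, then it is a weak focus of order
at most $c_\eps n^{1+\eps}$.
\end{cor}

We do not prove the exact semicontinuity of $\overline M$, and we do not treat wedges which
are not polynomial in $t$.

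\medskip
Let us explain the proof, which is transcendental. We see $\calC$ as $d$ points moving
holomorphically with $x$. For each $x$ they form a tree of clusters. In Section
\ref{sec:entropy} we show that the entropy of the partition into clusters, integrated over all
scales, is almost subharmonic in $x$. This is a kind of second main theorem, close in spirit to
the potential-theoretic one of Eremenko and Sodin \cite{ES} and to Yamanoi's theorem on
moving targets \cite{Yam}. Its error term is polynomial in the number of points, so it is
useful only for small sets of sheets.

In Section \ref{sec:sheets} we measure the distance between two sheets by means of their
jets, in such a way that the nodes of $\calC$ become invisible. For this we use a differential
equation of low degree satisfied by the curve. The idea of producing it by linear algebra in
the jet space comes from the work of Ellenberg, Solymosi and Zahl on tangencies
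(\cite{ESZ}, \cite{Zahl}).

In Section \ref{sec:proof} we pass from clusters of $m$ sheets to clusters of $m/d^\eps$
sheets, by applying the entropy inequality to a random sample. Each step loses only a factor
$d^{O(\eps^2)}$, and after $1/\eps$ steps we reach individual pairs of sheets.

\section{Background and terminology}\label{sec:not}

In this section we fix some conventions from potential theory and about finite metric spaces.

The letter $C$ denotes large absolute constants, which may change at each occurrence. We
write $D(z,r)$ for a disc and $D_r=D(0,r)$. Integrals are taken with respect to Lebesgue
measure divided by $2\pi$, so that $\Delta\log|z|$ is the unit mass at $0$. We say that $f$ is
\emph{within $E$} of $f'$ if $|f-f'|\le E$. If $f$ is within $E$ of a subharmonic function
on the support of a test function $\theta\ge0$, then $\int f\Delta\theta\ge-E\int|\Delta\theta|$.

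Let $f$ be $W$-Lipschitz, $W\ge2$, on a disc of fixed radius. Comparing $f$ with its means
over discs of radius $W^{-3}$ and using the Green function, one gets on any fixed smaller disc:
\begin{enumerate}
\item[(P1)] if $|\Delta f|$ has mass at most $\omega$, then $f$ is within
$C(1+\omega)\log W$ of a harmonic function;
\item[(P2)] the oscillation of $f$ is at most $C(\log W\int|\nabla f|^2)^{1/2}+C/W$.
\end{enumerate}

Let $\rho$ be a metric on a set with $n$ elements and $u_{ij}=\log\rho_{ij}$. We denote by
$\hat u_{ij}$ the minimum, over all chains from $i$ to $j$, of the largest value of $u$ on a
link of the chain. Then:
\[
 u_{ij}-\log n\le\hat u_{ij}\le u_{ij},\qquad \hat u_{ik}\le\max(\hat u_{ij},\hat u_{jk}).
\]
The equivalence classes of the relation $\hat u_{ij}\le\lambda$ are the
\emph{$\lambda$-clusters}. As $\lambda$ varies, fewer than $2n$ sets occur as clusters.

\section{The entropy of a moving finite set}\label{sec:entropy}

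This section does not involve the curve $\calC$. We state the entropy inequality, we replace
the entropy by a convex function on a symmetric space, and we deduce the inequality from
this convexity.

\subsection{The entropy inequality}

Let $S$ be a finite set whose elements have positive integer weights $a_i$, of sum $n\ge2$.
Write $|B|$ for the weight of $B\subset S$. For a metric $\rho$ on $S$ we define:
\[
 \Pi(\lambda)=\sum_{\lambda\text{-clusters }B}|B|\log|B|,\qquad
 \Psi_S=\Psi(\rho)=\int\lambda\,d\Pi(\lambda).
\]
The measure $d\Pi$ is positive, of mass $H=\sum a_i\log(n/a_i)\le n\log n$. The function
$\Psi$ is increasing in $\rho$, and $\Psi(e^t\rho)=\Psi(\rho)+tH$. Hence it is
$H$-Lipschitz in $(u_{ij})$ for the supremum norm. We also define:
\[
 v_{ijk}=\tfrac12\log(\rho_{ij}^2+\rho_{ik}^2+\rho_{jk}^2),\qquad
 P_S=\sum_{i\neq j}\ \sum_{k\in S}v_{ijk}.
\]
The value $k=j$ is allowed, and $v_{ijj}-u_{ij}$ is a constant.

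\begin{theo}\label{theo:entropy}
Let $(Y_i)_{i\in S}$ be holomorphic maps from $D_{100}$ to a hermitian space, and
$\rho_{ij}=|Y_i-Y_j|$. Assume that the functions $u_{ij}$ are $W$-Lipschitz, where
$W\ge n+1$. Then for $0<\delta\le1$, the function $\Psi_S+\delta P_S$ is within
$(n\delta^{-1}\log W)^C$ of a subharmonic function on $D_2$.
\end{theo}

\subsection{A convex model}

Let $\mathcal P$ be the space of positive definite hermitian forms on $\CC^S$, with the
metric $\tr(Q^{-1}dQ)^2$ of nonpositive curvature. Let $(\mathbf e_i)$ be the standard basis. A
form $Q$ defines the metric $\rho_Q(i,j)=Q(\mathbf e_i-\mathbf e_j)^{1/2}$ on $S$.

\begin{lem}\label{lem:convex}
There is an increasing, geodesically convex function $f$ on $\mathcal P$ such that
$f(e^{2t}Q)=f(Q)+tH$ and $|f(Q)-\Psi(\rho_Q)|\le n^C$.
\end{lem}

\begin{proof}
Let $\xi\in S$ be random with law $(a_i/n)$, and let $Z$ be an independent Gaussian vector
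with density proportional to $e^{-Q}$. Let $I(Q)$ be $n$ times the mutual information
between $\xi$ and $\mathbf e_\xi+Z$. It increases with $Q$. Set:
\[
 f(Q)=\int_\RR\big(I(e^{-2\lambda}Q)-H\one_{\lambda<0}\big)\,d\lambda .
\]
Assume that $\lambda$ is at distance $t$ from the jumps of $\Pi$. For the form
$e^{-2\lambda}Q$, the $\lambda$-clusters have diameters at most $ne^{-t}$ and mutual
distances at least $e^t$. The observation determines the cluster of $\xi$ up to the error given
by Fano's inequality, and given this cluster it carries information $O(n^2e^{-2t})$. Thus
$I(e^{-2\lambda}Q)=n\log n-\Pi(\lambda)+O(n^Ce^{-t})$, and integration gives the
comparison with $\Psi$.

Every geodesic lies in a flat, made of the forms $\sum e^{2s_a}|z_a|^2$ for some linear
coordinates $z_a$. Two Gaussian observations of a coordinate with independent noises are
equivalent to one observation with the sum of the precisions. Moreover, mutual information is
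submodular on sets of observations which are independent given $\xi$. Therefore $f$ is a
submodular function of $s=(s_a)$. After mollification, its Hessian has nonpositive
off-diagonal entries. Its rows have sum zero, because $f(s+t(1,\dots,1))=f(s)+tH$. Such a
matrix is positive semidefinite. (This is the principle of Lov\'asz's extension \cite{Lov}.)
\end{proof}

Convexity does not imply subharmonicity along holomorphic families. The next lemma
controls the defect for the families given by the Fock norm.

\begin{lem}\label{lem:fock}
Let $v\mapsto F_v$ be an injective linear map from $\CC^S$ to vector-valued polynomials,
and let $A\ge1$. Let $Q_z(v)$ be the mean of $|F_v(z+\zeta)|^2$ for the Gaussian probability
measure proportional to $e^{-A|\zeta|^2}$. Then $f(Q_z)$ is within $n^C\sqrt A$ of a
subharmonic function on $D_1$.
\end{lem}

\begin{proof}
Set $\tau=\sqrt A$ and consider the Moreau envelope
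\[
f_\tau(Q)=\min_{Q'}\big(f(Q')+\dist(Q,Q')^2/2\tau\big).
\]
As $f$ is $H$-Lipschitz, $|f-f_\tau|\le H^2\tau$. The minimizer is unique and is a
$1$-Lipschitz function of $Q$ (see \cite[Section 2.2]{Bac}). We will show that
$f_\tau(Q_z)+n^2A|z|^2/\tau$ is subharmonic. By translation, it is enough to study its circle
means at $z=0$.

Choose a basis in which $Q_0$ is the identity and the minimizer is $e^{-\tau E}$, with
$E=\mathrm{diag}(e_a)$. The velocity $E$ of the geodesic from $e^{-\tau E}$ to $Q_0$ is a
subgradient of $f$ at its origin. Since $f$ is increasing, $e_a\ge0$. In a parallel frame, the
Jacobi equation along this geodesic is $J_{ab}''=\kappa_{ab}^2J_{ab}$, with
$\kappa_{ab}=|e_a-e_b|/2$. The minimum of $\int_0^\tau(|J'|^2+\kappa^2|J|^2)$ under the
sole condition $J(\tau)=1$ is $\kappa\tanh(\tau\kappa)\ge(\kappa-1/\tau)_+$. In the
second variation formula for the energy, the first order term at the free end cancels with the one
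in the subgradient inequality. Hence, for small hermitian $X$:
\begin{equation}\label{eq:second}
 f_\tau(e^X)\ge f_\tau(Q_0)+\tr(EX)+\frac12\sum_{a,b}(\kappa_{ab}-1/\tau)_+|X_{ab}|^2
 +o(|X|^2).
\end{equation}

Let $\iota$ be the isometry $v\mapsto F_v$ into the Fock space. There the derivation
$\partial$ satisfies $\partial\partial^*=\partial^*\partial+A$, and
$Q_z=(e^{z\partial}\iota)^*(e^{z\partial}\iota)$. Set $B=\iota^*\partial\iota$ and
$G=\iota^*\partial^*\partial\iota$. Then $G\ge B^*B$ and $G+A\ge BB^*$. Therefore
$\mathcal T=G-(B^*B+BB^*)/2$ satisfies:
\[
 \mathcal T\ge\tfrac12(B^*B-BB^*),\qquad\mathcal T\ge-A/2 .
\]
Apply \eqref{eq:second} to $X=\log Q_z$. The mean of $f_\tau(Q_z)-f_\tau(Q_0)$ over
$|z|=r$ is at least:
\[
 r^2\Big(\tr(E\mathcal T)+\sum_{a,b}(\kappa_{ab}-1/\tau)_+|B_{ab}|^2\Big)+o(r^2).
\]
Define $E'=\mathrm{diag}(e'_a)$ by keeping the smallest $e_a$ and replacing each gap $t$
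between consecutive $e_a$'s by $(t-2/\tau)_+$. Then $E'\ge0$, $0\le E-E'\le2n/\tau$ and
$|e'_a-e'_b|/2\le(\kappa_{ab}-1/\tau)_+$. Consequently:
\[
 \tr(E'\mathcal T)\ge\frac12\sum_{a,b}(e'_b-e'_a)|B_{ab}|^2
 \ge-\sum_{a,b}(\kappa_{ab}-1/\tau)_+|B_{ab}|^2 ,
\]
and $\tr((E-E')\mathcal T)\ge-n^2A/\tau$. The Blaschke--Privalov criterion concludes the proof.
\end{proof}

\subsection{Proof of the entropy inequality}

\begin{lem}\label{lem:local}
Suppose that the hypotheses of Theorem \ref{theo:entropy} hold on $D_8$, and that
$\Delta P_S$ has mass at most $\omega$ there, with $\omega\ge1$. Then
$\Psi_S(0)\le\mean_{D_1}\Psi_S+n^C(\omega\log W)^{3/4}$.
\end{lem}

\begin{proof}
The functions $v_{ijk}$ are subharmonic. By (P1), they are within
$\omega_1=C\omega\log W$ of harmonic functions on $D_4$. By Harnack's inequality, each
positive function $v_{ijk}-u_{ij}+\omega_1$ varies by a bounded factor on $D_3$.

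Suppose that at $z=0$ there is a cluster $B\ne S$, not reduced to a point, whose distance to
$S\setminus B$ exceeds $e^{C\omega_1}$ times its diameter. Then this ratio exceeds $10n$
on $D_3$. Hence $\Psi_S=\Psi_B+\Psi_{S/B}+O(n^C)$ on $D_3$, where $S/B$ is obtained by
replacing $B$ by one of its points, with weight $|B|$. After fewer than $n$ such splittings,
we may assume that there is no such cluster. Then all the $u_{ij}$ are within $Cn\omega_1$
of each other at $0$, and so on $D_3$.

Subtract one of the $Y_i$ from all of them and multiply by a holomorphic unit. This changes
$\Psi_S$ by a harmonic function, and we can achieve $|Y_i|\le1$ and
$\rho_{ij}\ge e^{-\Omega}$ on $D_2$, with $\Omega=Cn\omega_1$. Let $F_{\mathbf e_i}$ be
the Taylor polynomial of $Y_i$ of degree $C\Omega$, with the extra coordinates
$e^{-\Omega}\mathbf e_i$. Apply Lemma \ref{lem:fock} with $A=\Omega^{3/2}$.

We have $|F_{\mathbf e_i}(\zeta)|\le(2+|\zeta|)^{C\Omega}$. So the region
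$|\zeta|>\sigma:=C\Omega^{-1/4}$ contributes less than $e^{-2\Omega}$ to
$Q_z(\mathbf e_i-\mathbf e_j)$. We may assume $\sigma<1/10$, since the lemma is trivial for
bounded $\Omega$. Then, on $D_1$:
\[
 u_{ij}(z)-C\le\log\rho_{Q_z}(i,j)\le\sup_{|\zeta|\le\sigma}u_{ij}(z+\zeta)+C .
\]
On $D_{5/4}$, the function $u_{ij}$ is the sum of a harmonic function with gradient
$O(\Omega)$ and of the logarithmic potential of a positive measure of mass $O(\Omega)$. As
$\log|z+\zeta-a|-\log|z-a|\le\sigma/|z-a|$, the difference between the two bounds has mean
$O(\Omega\sigma)=O(\Omega^{3/4})$ on $D_1$. We conclude by Lemmas \ref{lem:convex}
and \ref{lem:fock}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:entropy}]
Let $F=\Psi_S+\delta P_S$. Fix $z\in D_2$ and set
$N(r)=\mean_{D(z,r)}P_S-P_S(z)$. The mass of $\Delta P_S$ on $D(z,8r)$ is at most
$CN(16r)$. Rescaling Lemma \ref{lem:local}, we get for $r\le1$:
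\[
 F(z)\le\mean_{D(z,r)}F+(n\log W)^C\,(1+N(16r))^{3/4}-\delta N(r).
\]
If $N(16r)\le\max(2,N(r))^{7/6}$, the sum of the last two terms is at most
$E_0=(n\delta^{-1}\log W)^C$. As $N\le W^C$, this condition cannot fail for more than
$C+C\log\log W$ consecutive radii $16^{-i}r_0$. So there is $\sigma\ge(2\log W)^{-C}$
such that for every $z\in D_2$ and $r_0\le1$:
\begin{equation}\label{eq:onerad}
 F(z)\le\mean_{D(z,r)}F+E_0\quad\text{for some }r\in[\sigma r_0,r_0].
\end{equation}

Let $F^*$ be the largest subharmonic minorant of $F$ on $\overline D_2$. It is harmonic
outside the set $Z=\{F^*=F\}$, which contains the boundary. By the usual translation argument
\cite{Wal}, it is H\"older of exponent $1/2$ with constant $W^C$. Choose $\eta=W^{-C}$
such that $F-F^*\le1$ at distance at most $2\eta$ from $Z$, and let
$b(t)=(1+\log^+(t/\eta))^{1/2}$. Maximize
\[
 F(z)-F^*(z)-E_1\,b(|z-a|),\qquad E_1=CE_0\sigma^{-2}\log^2W,
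\]
over $(z,a)\in\overline D_2\times Z$. Suppose that $t=|z-a|>2\eta$ at the maximum. Then
$a$ is a nearest point of $Z$, so $F^*$ is harmonic on $D(z,t)$. On $D(z,t/2)$ we have
$\Delta\, b(|\cdot-a|)\le-1/(Ct^2\log^{3/2}W)$. This contradicts \eqref{eq:onerad} for
$r_0=t/2$. Hence the maximum is at most $1$, and $F-F^*\le1+E_1b(4)$.
\end{proof}

\section{Distances between the sheets of a curve}\label{sec:sheets}

In this section we define a metric on the fibres of a projection of $\calC$, and a tree of
charts on which Theorem \ref{theo:entropy} can be applied to it. Care is needed because the
mutual distances of the critical values have no lower bound in terms of $d$.

\subsection{Notations}

We fix a small $\eps>0$, then $\gamma>0$ small in terms of $\eps$. It is enough to prove
Theorem \ref{theo:main} for $d$ large in terms of both, and with $d^{C\eps}$ instead of
$d^\eps$. We set:
\begin{gather*}
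 T=d+g,\qquad K=d^{\eps},\qquad K_0=d^{\eps^2},\qquad w=\lfloor d^\gamma\rfloor,\\
 N=\lceil4/\gamma\rceil,\qquad M=Nw+1,\qquad W=\exp(w^8).
\end{gather*}
The letter $c$ denotes large constants which depend only on $\eps$. We write $A\lesssim B$
if $A\le w^cB$. In particular $M\lesssim1$ and $\log W\lesssim1$. We choose $\gamma$ so
that all the factors $w^c$ which occur are at most $K_0$.

Take generic affine coordinates centred at $O$. The projection $x$ of the normalization
$\tilde\calC$ has degree $d$, and its ramification divisor $\mathrm{Ram}$ has degree at most
$2T$. The \emph{sheets} $y_1,\dots,y_d$ are the local determinations of $y$, and
$\eta_{ij}=y_i-y_j$. The numbering is only local, but all the expressions which we integrate
over $\CC$ are symmetric.

Let $\Sigma\subset\CC$ consist of $0$, of the critical values, and of the zeros of those
derivatives $\eta_{ij}^{(s)}$, $0\le s\le d$, which do not vanish identically. Then
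$|\Sigma|\le d^C$. Choose sets
\[
 \{0\}=\Sigma_0\subset\Sigma_1\subset\dots\subset\Sigma_J=\Sigma,\qquad 1\le J\le c,
\]
such that \emph{a disc which misses $\Sigma_\ell$ contains at most $K_0^2$ points of
$\Sigma_{\ell+1}$}. As in \cite{HW}, it suffices to keep each nonzero point of
$\Sigma_{\ell+1}$ with probability $1/K_0$, because discs cut out only $d^C$ subsets of
$\Sigma$.

\begin{lem}\label{lem:growth}
Let $f\ne0$ be holomorphic on $D_1$, with graph contained in an algebraic curve of degree at
most $d^C$. Then $f=Be^G$, where $B$ is a polynomial of degree at most $d^C$ with roots in
$D_1$, and $|G'|\le d^C$ on $D_{3/4}$. In particular
$\sup_{D_{1/2}}|f|\le e^{d^C}\sup_{D_{1/8}}|f|$.
\end{lem}

\begin{proof}
By B\'ezout's theorem, the number of zeros of $f$ and the variation of $\arg f$ along a
segment are at most $d^C$. So the oscillation of $\mathrm{Im}\,G$ is at most $d^C$.
\end{proof}

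\subsection{A differential equation}

The following lemma says that two sheets can be almost tangent to high order only near few
points of $\tilde\calC$.

\begin{lem}\label{lem:ode}
There is a measure $\varpi\ge\mathrm{Ram}$ on $\tilde\calC$, of mass $\lesssim T$, with the
following property. Suppose that the sheets $i,j$ are holomorphic on $D(x,r)$ and that each
of them has $\varpi$-mass at most $1/10$ there. For $0\le\ell<J$, write
$\eta_{ij}^{(\ell M)}(x+z)=\sum b_sz^s$. Then for $t=re^{-w^7}$, the maximum of
$|b_s|t^s$ is attained at some $s\le M$.
\end{lem}

\begin{proof}
Fix $\ell$. The polynomials of degree at most $w$ in $y^{(\ell M)},\dots,y^{(\ell M+N)}$
have poles bounded by the divisor $w(x^*\infty+2(JM+N)\mathrm{Ram})$, of degree
$\lesssim T$. They span a space of dimension at most $d^3$, while the number of monomials is
between $d^3+1$ and $d^6$. So some nonzero polynomial $F$ of degree at most $w$ vanishes
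on these functions.

Let $A_\alpha$ be the function on $\tilde\calC$ defined by $\partial^\alpha F/\alpha!$. The
\emph{type} of $\alpha=(\alpha_0,\dots,\alpha_N)$ is $(\sum\alpha_k,\sum k\alpha_k)$. Let
$A_{mn}$ be the vector of the $A_\alpha$ of type $(m,n)$. On the components where
$A_{mn}\not\equiv0$, the positive part of $\Delta\log|A_{mn}|$ has total mass
$\lesssim T$. We let $\varpi$ be the sum of $\mathrm{Ram}$ and of these measures, over all
$\ell,m,n$.

Translate and rescale so that the disc is $D_1$. We claim that on each of the two sheets:
\begin{equation}\label{eq:frozen}
 |A_{mn}(z)-A_{mn}(0)|\le d^C|z|\,|A_{mn}(0)|\qquad\text{for }|z|\le d^{-C}.
\end{equation}
Indeed, write $A_{mn}=Be^G$ on $D_{3/4}$, where $-\log|B|$ is a Green potential of mass at
most $1/10$. If $|B|=t$ is small at a point of $D_{1/2}$, the mean of $\log|B|$ on the circle
of radius $t$ around it lies between $\frac1{10}\log t-C$ and $\log t+C$. Thus
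$1/C\le|B|\le1$ on $D_{1/2}$. Lemma \ref{lem:growth}, applied to the coordinates of $A_{mn}$,
and Harnack's inequality then give $|G'|\le d^C$ on $D_{1/4}$. This proves \eqref{eq:frozen}.

Suppose that the conclusion fails. Let $f=\eta_{ij}^{(\ell M)}$ and
$b(t)=\max_s|b_s|t^s$. For $-w^7\le\log t\le-w^7/2$, the slope of $\log b$ as a function of
$\log t$ is larger than $M$. By Lemma \ref{lem:growth}, $b(2t)\le e^{d^C}b(t)$. Hence, for
$k\le N$:
\begin{equation}\label{eq:sizes}
 \sup_{D_t}|f^{(k)}|\le d^{CN}\,b(t)\,t^{-k},\qquad
 \sup_{D_t}|f^{(k)}-f^{(k)}(0)|\ge b(t)\,t^{-k}.
\end{equation}
Consider the nonzero numbers $|A^j_{mn}(0)|\,b(t)^mt^{-n}$, where the upper index denotes the
sheet. There is at least one of them since $F\ne0$, and $m\ge1$ for all of them since $A_{00}=0$. As
$M>Nw$, the logarithm of the ratio of two of them is monotone in $\log t$, with slope at least
$1$ in absolute value. There are $O(Nw^2)$ types. So we can choose $t$ in our range such
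that one of these numbers, of type $(m,n)$, exceeds all the others by a factor $e^{w^2}$.

Choose $\alpha$ of type $(m,n)$ with $|A^j_\alpha(0)|$ maximal, and $k$ with
$\alpha_k\ge1$. Set $U=|A^j_{mn}(0)|\,b(t)\,t^{-k}$. For $\alpha'$ of type $(m-1,n-k)$,
expand $A^i_{\alpha'}$ by Taylor's formula at the jet of the sheet $j$. The only term of type
$(m,n)$ is the one linear in $f^{(k)}$. By \eqref{eq:frozen} and \eqref{eq:sizes}, on $D_t$:
\[
 A^i_{\alpha'}(z)=(\alpha'_k+1)\,A^j_{\alpha'+\mathbf e_k}(0)\,f^{(k)}(z)
 +O\big(d^{CNw}e^{-w^2}U\big).
\]
Thus $|A^i_{m-1,n-k}(0)|\le d^{CN}U$, whereas its coordinate $\alpha'=\alpha-\mathbf e_k$
varies by at least $d^{-C}U$ on $D_t$. This contradicts \eqref{eq:frozen}.
\end{proof}

\subsection{The metric}

For $\ell<J$, we say that a sheet is \emph{$\ell$-regular} at $x$ if it is holomorphic on
$D(x,\dist(x,\Sigma_\ell)/w)$ and has $\varpi$-mass at most $1/10$ there. All sheets are
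declared $J$-regular. An $\ell$-regular sheet is $\ell'$-regular for $\ell'\ge\ell$. We define:
\[
 r_\ell=\Big(\sum_{a\in\Sigma_\ell}|x-a|^{-2}\Big)^{-1/2},\qquad
 \omega_s=\prod_{b=0}^{s-1}\frac{r_{\lfloor b/M\rfloor}}{W},\qquad
 \rho_{ij}^2=\sum_{s=0}^{JM}\omega_s^2\,|\eta_{ij}^{(s)}|^2 .
\]
\emph{From now on $u$, $\hat u$, $v$ and the clusters refer to the metric $\rho$ on the set of
all the sheets.} The function $\log r_\ell$ is within $C\log d$ of $\log\dist(x,\Sigma_\ell)$.
Outside $\Sigma_\ell$, the function $\sigma_\ell=-\Delta\log r_\ell$ is nonnegative, with
integral $|\Sigma_\ell|-1$. Moreover $r_\ell$ decreases with $\ell$, $|\nabla r_\ell|\le1$,
and $r_\ell^2$ is smooth with Hessian at most $C$.

If $i,j$ are $\ell$-regular at $x$ and $\ell<J$, Lemma \ref{lem:ode} gives:
\begin{equation}\label{eq:tail}
 \omega_{\ell M}\,(r_\ell/W)^{s-\ell M}\,|\eta_{ij}^{(s)}|\le W^{-1/2}\rho_{ij}
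 \qquad\text{for }(\ell+1)M<s\le JM+2 .
\end{equation}
So the terms with $s>(\ell+1)M$ make up at most a fraction $W^{-1/2}$ of $\rho_{ij}^2$.
Differentiating $\rho_{ij}^2$ term by term, we also get
$|\nabla u_{ij}|+|\Delta u_{ij}|^{1/2}\le W^C/r_\ell$. For arbitrary sheets, Lemma
\ref{lem:growth} bounds the same quantity by $d^C/\dist(x,\Sigma)$.

Near $a\in\Sigma$ we have $u_{ij}=\kappa^a_{ij}\log|x-a|+\text{const}+o(1)$. Here
$\kappa^a_{ij}\ge-JM$, and $\kappa^a_{ij}\ge0$ if neither sheet is ramified at $a$. We regard
$\kappa^a_{ij}$ as an atom of $\Delta u_{ij}$. As $0\in\Sigma_0$:
\begin{equation}\label{eq:ends}
 \kappa^0_{ij}=\ord_x(y_i-y_j),\qquad u_{ij}=\log|x|+O(1)\ \text{ at infinity}.
\end{equation}
Let $e_i$ be the measure with density
\[
 M\sum_{\ell=1}^{J-1}\sigma_\ell\,\big(W^{-1/2}+\one_{i\text{ is not }(\ell-1)\text{-regular}}\big)
\]
and with an atom $JM$ at each point where the sheet $i$ is ramified. The Laplacian of
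$\log\sum e^{\varphi_s}$ is at least the corresponding weighted mean of the
$\Delta\varphi_s$. Therefore:
\begin{equation}\label{eq:mu}
 \mu_{ij}:=\Delta u_{ij}+e_i+e_j\ge0,\qquad \Delta v_{ijk}\ge-(e_i+e_j+e_k).
\end{equation}

\begin{lem}\label{lem:mass}
One has $\int\sum_ie_i\lesssim K_0^2T$ and $\int\sum_{i\ne j}\mu_{ij}\lesssim dK_0^2T$.
\end{lem}

\begin{proof}
Cover $\CC\setminus\Sigma_{\ell-1}$ by discs $B$ of radius $\dist(\cdot,\Sigma_{\ell-1})/10$,
such that the discs $4B$ have bounded overlap. Form $r'$ like $r_\ell$, using only the points of
$\Sigma_\ell\cap4B$ and a nearest point of $\Sigma_{\ell-1}$. Then
$|\log(r_\ell/r')|\le C\log d$ on $2B$, and so $\int_B\sigma_\ell\le K_0^2+C\log d$.

A component of $x^{-1}(2B)$ of degree $e\ge2$ has ramification at least $e/2$. So at each
point of $B$, at most $10\varpi(x^{-1}(2B))$ sheets are not $(\ell-1)$-regular. Summing over
$B$ gives the first bound. The second one follows, since $\sum_{i\neq j}\Delta u_{ij}$ has
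total mass $d(d-1)$ by \eqref{eq:ends}.
\end{proof}

\subsection{Necks and charts}

Fix $a\in\Sigma$. The circles centred at $a$ through the other points of $\Sigma$ cut the
plane into annuli. On each of them, away from collars of width $1$ in $\log|x-a|$, every
function $\log(\omega_s|\eta^{(s)}_{ij}|)\not\equiv-\infty$ is within $d^C$ of an affine
function of $\log|x-a|$. For $\omega_s$ this is clear. The function $\eta_{ij}^{(s)}$ has no
zeros on a cyclic cover of degree at most $d^2$, so its logarithmic circle means are affine, and
Lemma \ref{lem:growth} bounds its logarithmic derivative.

Let $B_a\subset\RR$ consist of $0$, of the logarithms of the radii of those circles, and of the
points where two of these affine functions cross. Then $|B_a|\le d^C$. The annuli on which
$\log|x-a|$ is at distance more than $1$ from $B_a$ are the \emph{necks}. A function $F$ on
$\CC\setminus\Sigma$ is \emph{tame} if on each neck it is within $d^C$ of an affine function
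of $\log|x-a|$. We denote by $F_a$ and $F_\infty$ its slopes at $a$ and at infinity. The
functions $\log r_\ell$ are tame. So is any symmetric $d^C$-Lipschitz function of the $u_{ij}$
which is linear as long as their order does not change.

Let $R_0$ be a sufficiently large absolute power of $d$. Let $\chi_a$ be a smooth function of
$\log|x-a|$, equal to $1$ within $R_0$ of $B_a$ and to $0$ beyond $2R_0$, with $k$-th
derivative $O(R_0^{-k})$ for $k\le2$. The product $\chi=\prod_a\chi_a$ has compact support
in $\CC\setminus\Sigma$, and $\int(|\Delta\chi|+|\nabla\chi|^2)\le d^C/R_0$. Order $\Sigma$
and write $1-\chi=\sum_a(1-\chi_a)\prod_{b<a}\chi_b$. Each term is supported in necks and
satisfies the same bound. Green's formula on each neck gives, for tame $F$:
\begin{equation}\label{eq:green}
 \int F\Delta\chi=F_\infty-\sum_{a\in\Sigma}F_a+O(d^{-10}).
\end{equation}
Applying this to $\sum u_{ij}$ and to the functions $\log r_\ell$, we obtain:
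\begin{equation}\label{eq:neckmass}
 \int_{\CC\setminus\Sigma}(1-\chi)\sum_{i\ne j}\mu_{ij}\le1 .
\end{equation}

A \emph{chart} $D$ \emph{of class $\ell$ and size $R$} is a map $\phi_D:D_{200}\to\CC$ of
the form $\phi_D(z)=a+be^{Rz}$, where $a\in\Sigma_\ell$ and
$\dist(\phi_D,\Sigma_\ell)\ge|\phi_D-a|/2$. It need not be injective. We write $\phi_*\theta$
for the sum of a function $\theta$ over the fibres of $\phi$.

\begin{lem}\label{lem:tree}
There is a finite forest of charts $D$, of depth at most $c$, with weights $\alpha_D>0$ and test
functions $0\le\theta_D\le1$ supported in $D_1$, such that:
\begin{enumerate}[(a)]
\item each child $D'$ of $D$ is of the form $\phi_D\circ\tau_{D'}$, with
$\tau_{D'}:D_{200}\to D_2$ holomorphic, and has the class of $D$ or the next one;
\item $\sum_{\text{roots}}\alpha_D(\phi_D)_*\theta_D=\chi$, and
$\alpha_D\theta_D=\sum_{\text{children}}\alpha_{D'}(\tau_{D'})_*\theta_{D'}$ if $D$ is not a leaf;
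\item $\int|\Delta\theta_D|\le c+\xi_D$, where $\xi_D\geq 0$ and $\sum_D\alpha_D\xi_D\le d^{-10}$;
\item $\sum_D\alpha_D\,\#\phi_D^{-1}(x)\le c$ for every $x$;
\item the roots have class $0$ and total weight at most $d^{-10}$, and the children of $D$
have total weight at most $K_0^C\alpha_D$;
\item all sizes are at most $R_0$, and in class $<J$ they are at least $1/c$; the leaves have
size at most $1/R_0$, and their parents have class $J$.
\end{enumerate}
\end{lem}

\begin{proof}
We use three ways of covering, each with bounded overlap and with a partition of unity
whose members are $C^2$-bounded in the charts.

\emph{Covering an annulus} centred at $a$. Take a Whitney partition of unity in $\log|x-a|$,
at a scale $R\in4\pi\mathbb N$ comparable to the minimum of $R_0$ and of a small multiple of
the distance to the ends. For each member which meets the support of $\chi$, take one chart of
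size $R$ and relative weight $4\pi/R$. Multiply that member by a bump function of
$\mathrm{Im}\,z$ whose translates by $\frac12\mathbb Z$ have sum $1$. The weighted
push-forward of the product is the original member. The support of $\chi_a$ is covered by
$|B_a|$ intervals of length $4R_0$, so the total weight is at most $C+d^C/R_0$. The roots are
obtained in this way from $\CC^*$, for which the term $C$ is absent.

\emph{Subdividing a chart.} Cover $D_1$ by $O(K_0^2)$ equal discs of relative weight $1$,
dividing the size by any prescribed factor between $10^3$ and $K_0$.

\emph{Opening a chart} of class $\ell<J$ and of small constant size. Its image lies in a disc
missing $\Sigma_\ell$, so it contains at most $K_0^2$ points of $\Sigma_{\ell+1}$. The
thick-thin decomposition covers the complement of these points in $\phi_D(D_1)$ by
$O(K_0^2)$ disjoint round annuli, centred at some of them, and by $K_0^C$ Whitney discs.
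Cover the annuli as above, and give relative weight $1$ to the discs. The new charts have class
$\ell+1$, and their sizes are bounded below by a constant multiple of the old one.

Starting from the roots, subdivide until the size is a small constant, open, and repeat. In class
$J$, subdivide until (f) holds. Let $\alpha_D$ be the product of the relative weights along the
path to $D$. Let $\theta_D$ be the product of $\chi$ and of the members of the partitions of
unity along this path. The maps $\tau$ have bounded derivatives on $D_1$. So (c) holds with
$\xi_D=c\int_{D_1}(|\Delta\chi|+|\nabla\chi|^2)$, by (d).
\end{proof}

We denote by $D^-$ the parent of $D$. A sheet is \emph{regular on} a chart $D$ of class
$\ell$ if it is holomorphic over $D_{100}$ and $\ell$-regular at all its points. It is then
regular on the descendants of $D$. By convention, no sheet is regular on the parent of a root.

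\begin{lem}\label{lem:regular}
\begin{enumerate}[(a)]
\item Let $b_D$ be $d$ minus the number of sheets regular on $D^-$. Then
$\sum_D\alpha_Db_D\lesssim K_0^CT$.
\item For sheets regular on $D$, the functions $u_{ij}$ are smooth on $D_{100}$, and
$|\nabla u_{ij}|+|\Delta u_{ij}|\le W^C$. There are holomorphic maps $Y_i$ such that
$\log|Y_i-Y_j|$ is $W^C$-Lipschitz and within $w^2$ of $u_{ij}$.
\item If moreover $h$ is harmonic and $u_{ij}\le h$ on a disc $B\subset D_{100}$, then
$\sup(h-u_{ij})\lesssim1+\inf(h-u_{ij})$ on the concentric disc $(1-1/\log W)B$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) As in Lemma \ref{lem:mass}, the number of sheets which are not regular on a chart is at
most $10$ times the mass of $\varpi$ pulled back over $D_{200}$. Use Lemma
\ref{lem:tree} (d) and (e).

(b) The bounds on $u_{ij}$ were obtained after \eqref{eq:tail}. For
$s\le\min(\ell+1,J)M$, the centres of $D$ and of its ancestors provide holomorphic functions
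$G_s$, with $|G_s'|\le d^C$, whose real parts are within $CJM\log d$ of $\log\omega_s$. Take
$Y_i=(e^{G_s}y_i^{(s)})_s$ and use \eqref{eq:tail}, or Lemma \ref{lem:growth} if $\ell=J$.

(c) The function $h-\log|Y_i-Y_j|+w^2$ is nonnegative and superharmonic on $B$. It is within
$1$ of its means over discs of relative radius $W^{-C}$. By the Riesz representation, these means
are at most $\log^CW$ times its value at any point of the smaller disc.
\end{proof}

\subsection{The entropy inequality for regular sheets}

We set $\delta=K^{-4}$ and
\[
 \psi(n)=n\log n+\delta n^2(n-1).
\]
Then $\psi(0)=\psi(1)=0$, and $\psi(n+1)-\psi(n)\lesssim1$ for $n\le K^2$. Let $S$ be a
set of sheets regular on $D$, and $h$ a harmonic function with $\hat u_{ij}\le h$ on $D_2$ for
$i,j\in S$. We define:
\begin{equation}\label{eq:PhiS}
 \Phi_S=\int_{-\infty}^{h}\ \sum_{\lambda\text{-clusters }B}\psi(|B\cap S|)\,d\lambda
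 =\psi(|S|)h-\Psi_S-\delta P_S+O(|S|^C\log d).
\end{equation}
By Theorem \ref{theo:entropy}, $\Phi_S$ is always within $d^C$ of a superharmonic function.
For small $S$ we need more. Let $G$ be a sufficiently large absolute power of $K$. A pair
$\{i,j\}\subset S$ is \emph{isolated} at a point if $u_{ik}\ge u_{ij}+G$ there for all the
other $k\in S$.

\begin{prop}\label{prop:gain}
If $|S|\le K^2$, and $0\le\theta\le1$ is a test function supported in $D_1$, then:
\[
 \int\theta\sum_{\{i,j\}\text{ isolated}}\mu_{ij}\ +\int\Phi_S\Delta\theta\ \le\
 G\int|\Delta\theta|+C\int\theta\sum_{i\in S}e_i+W^{-1}.
\]
\end{prop}

\begin{proof}
Let $g_{ijk}=v_{ijk}-u_{ij}\ge0$. Take a smooth cutoff $b$ equal to $0$ below $1/2$ and to
$1$ above $1$, and set $b_{ij}=\prod_{k\ne i,j}b(g_{ijk}/G)$. It is equal to $1$ where the
pair is isolated, and at each point the pairs with $b_{ij}>0$ are disjoint. For a set $\calM$ of
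disjoint pairs, let $b_\calM=\prod_{\calM}b_{ij}\prod_{\text{other pairs}}(1-b_{ij})$.
Then $\sum b_\calM=1$.

On the support of $b_\calM$ we have
$\Psi_S=\Psi_{S/\calM}+2\log2\sum_\calM u_{ij}+O(K^C)$, where $S/\calM$ has one point of
weight $2$ for each pair of $\calM$. By Theorem \ref{theo:entropy} and Lemma
\ref{lem:regular} (b), $\Psi_{S/\calM}+\frac\delta2P_S$ is within $K^C$ of a subharmonic
function. Test against $\theta b_\calM$ and sum:
\begin{equation}\label{eq:gain1}
 -\int\Phi_S\Delta\theta\ge\int\theta\Big(\frac\delta2\Delta P_S
 +2\log2\sum_{\{i,j\}} b_{ij}\Delta u_{ij}\Big)-K^C\sum_\calM\int|\Delta(\theta b_\calM)|.
\end{equation}
By the product rule, for any $\eta>0$, the sum $\sum_\calM|\Delta(\theta b_\calM)|$ is at most:
\[
 |\Delta\theta|+K^C\sum_{g=g_{ijk}}\one_{g\le G}\Big(\frac{|\nabla\theta|^2}{\theta+\eta}
 +(\theta+\eta)\frac{|\nabla g|^2}{G^2}+\theta\frac{|\Delta g|}G\Big).
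\]
Integrating $\log(1+\theta/\eta)$ and $e^{-g/G}$ against $\Delta\theta$, we get:
\[
 \int\frac{|\nabla\theta|^2}{\theta+\eta}\le\log(1+1/\eta)\int|\Delta\theta|,\qquad
 \int\theta e^{-g/G}\frac{|\nabla g|^2}{G^2}\le\int|\Delta\theta|+\int\theta\frac{|\Delta g|}G.
\]
Take $\eta=W^{-C}$. The last term of \eqref{eq:gain1} is then at most
\[
K^C\int|\Delta\theta|+K^CG^{-1}\int\theta\sum|\Delta v_{ijk}|+W^{-1},
\]
with $C$ independent of $G$. By \eqref{eq:mu},
$|\Delta v_{ijk}|\le\Delta v_{ijk}+2(e_i+e_j+e_k)$. So for $G\ge2K^C/\delta$ the middle
term is absorbed by $\frac\delta2\int\theta\Delta P_S$, up to
$C\delta|S|^2\int\theta\sum e_i$. Finally,
$\sum b_{ij}\Delta u_{ij}\ge\sum_{\text{isolated}}\mu_{ij}-\sum e_i$.
\end{proof}

\section{From large clusters to small clusters}\label{sec:proof}

In this section we prove Theorem \ref{theo:main}. We first reduce it to an inductive step,
whose proof occupies the remaining subsections.

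\subsection{The induction}

For $L>0$ define:
\[
 \rk^L_{ij}=\#\{k:\ u_{ik}\le u_{ij}+L\},\qquad
 X(m,L)=\int_\CC\ \sum_{i\ne j}\frac{\mu_{ij}}{\max(m,\rk^L_{ij})}.
\]
The count includes $k=i$ and $k=j$. At the points of $\Sigma$ we use the limits of the
differences $u_{ik}-u_{ij}$.

\begin{prop}\label{prop:step}
Let $4\le m\le d/K$, $m'=\max(4,m/K)$ and $G\le L\le KG$. There is $\Lambda$, with
$L\le\Lambda\lesssim L$, such that:
\[
 X(m',\Lambda)\lesssim K_0^C\big(X(m,L)+K^CT\big).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Lemma \ref{lem:mass}, $X(d/K,G)\lesssim KK_0^2T$. Applying the proposition at most
$1/\eps$ times, we get for some $\Lambda$:
\[
 X(4,\Lambda)\lesssim K_0^{C/\eps}K^CT\le d^{C\eps}T.
\]
Consider the atom at $x=0$. Fix $i$, and let $n$ be the number of $j\neq i$ for which
$\kappa^0_{ij}$ is maximal. For these $j$ we have $\rk^\Lambda_{ij}\le n+1$. So they
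contribute at least $\frac14\max_j\kappa^0_{ij}$. By \eqref{eq:ends},
$\beta(\calC,O)\le4X(4,\Lambda)$.
\end{proof}

\subsection{Witnesses and samples}

Write $X=X(m,L)$, and fix $q\in[1/m,1/m']$. In a fibre, label each sheet independently. It
is a \emph{witness} with probability $1/m$, it belongs to the \emph{sample} $\calS$ with
probability $q$, and otherwise it is blank. We will only take expectations fibre by fibre or chart
by chart, so the labels need not be invariant under monodromy.

The following events have probability at most $2de^{-K/2}$. We call them \emph{rare}:
\begin{itemize}
\item there is no witness;
\item at a given point, and among a given set of sheets, some cluster contains more than $K^2$
sheets of the sample and no witness.
\end{itemize}
Indeed, a sheet which is not blank is a witness with probability at least $1/(K+1)$. The total
weight of the charts is at most $d^c$. So in the sums below, whose terms are at most $d^c$, rare
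events contribute less than $d^{-10}$.

Our potential is:
\[
 \Phi=\int_\RR\ \sum_{\substack{\lambda\text{-clusters }B\\ \text{without witness}}}
 \psi(|B\cap\calS|)\,d\lambda\ \ge0 .
\]
For $i\in\calS$, with $k$ running over the witnesses, we also define:
\[
 U_i=-L\log\sum_ke^{-u_{ik}/L},\qquad \pi_{ik}=e^{(U_i-u_{ik})/L}.
\]
Let $\Var_i$ be the variance of $\nabla u_{ik}$ for the probability vector $(\pi_{ik})_k$. Then
$\Delta U_i=\sum_k\pi_{ik}\Delta u_{ik}-\Var_i/L$. We set:
\[
 \nu_i=\sum_k\pi_{ik}(\mu_{ik}+e_i+e_k)+\Var_i/L .
\]
If there is no witness, all these quantities are taken to be $0$. We put $\pi_{ik}=0$ unless
$i\in\calS$ and $k$ is a witness.

\begin{lem}\label{lem:nu}
One has $\EE\sum_i\pi_{ik}\lesssim q$ for each $k$, and
$\int\EE\sum_{i\in\calS}\nu_i\lesssim q(X+K_0^2T)$.
\end{lem}

\begin{proof}
The number $\pi_{ik}$ is at most $e$ divided by the number of witnesses counted by
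$\rk^L_{ik}$. Hence $\EE\pi_{ik}\le Cq/\max(m,\rk^L_{ik})$. The sum of $1/\rk^L_{ik}$
over $k$ is $O(\log d)$. So is the sum over $i$, because $\rk^L_{ik}$ counts all $j$ with
$u_{kj}\le u_{ki}$. This proves the first assertion and, with Lemma \ref{lem:mass}, bounds the
first part of $\nu_i$.

The function $\EE\sum_{i\in\calS}U_i$ has logarithmic singularities, with atoms
$\EE\sum\pi_{ik}\kappa^a_{ik}$, and its slope at infinity is nonnegative. So its Laplacian has
nonnegative total mass. This means that
$\int\EE\sum\Var_i/L\le\int\EE\sum\pi_{ik}\Delta u_{ik}$.
\end{proof}

\subsection{Calm sheets}

A \emph{node} is a chart $D$ together with a labelling of the sheets regular on it. We still
denote it by $D$, and now $\alpha_D$ includes the probability of the labelling. The children of
a node are the children of the chart, with the labellings which extend the given one. Parts
(b)--(e) of Lemma \ref{lem:tree} remain true.

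Let $\calR(D)$ be the set of witnesses regular on $D$. For $i\in\calS$ regular on $D$, define on
$D_{100}$:
\[
 t_i=\min_{k\in\calR(D)}\hat u_{ik},\qquad t_i^-=\min_{k\in\calR(D^-)}\hat u_{ik}.
\]
Statements about $\hat u$ are meant outside the finite set $\phi_D^{-1}(\Sigma)$. Note that
\begin{equation}\label{eq:same}
 \hat u_{ij}<t_i\ \Longrightarrow\ t_i=t_j .
\end{equation}
Let $U_i^-$, $\pi^-_{ik}$ and $\Var_i^-$ be defined like $U_i$, $\pi_{ik}$ and $\Var_i$, using
only the witnesses of $\calR(D^-)$. Set $\Lambda_0=L\log W$.

\begin{defn}
The sheet $i\in\calS$ is \emph{calm} at $D$ if it is regular on $D$, $\calR(D^-)\ne\emptyset$
and, on $D_{50}$:
\begin{enumerate}
\item $t_i$ and $t_i^-$ are within $\Lambda_0$ of a harmonic function $h_i$;
\item $\sum_k|\pi^-_{ik}(z)-\pi^-_{ik}(z')|\le1/10$ for all $z,z'$.
\end{enumerate}
\end{defn}

At a leaf the functions $u_{ij}$ oscillate by less than $1$. So all the sheets of the sample are
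calm there, unless there is no witness.

\begin{lem}\label{lem:calm}
Let $n_D$ be the number of sheets of the sample which are regular on $D$ but not calm. Then
$\sum_D\alpha_Dn_D\lesssim q(X/L+K_0^CT)$.
\end{lem}

\begin{proof}
Let $Q_i=\sum_{k\in\calR(D^-)}\pi_{ik}$. Denote by a bar the expectation over the labels of
the sheets which are not regular on $D$. Then $\bar Q_i$ and $\bar\nu_i$ are single-valued on
the chart. We claim that $i$ is calm as soon as:
\begin{equation}\label{eq:suff}
 \bar\nu_i(D_{100})\le w^{-20}L,\qquad \mean_{D_{60}}\bar Q_i\ge3/4 .
\end{equation}
This implies the lemma, by Markov's inequality. For the first condition use Lemmas
\ref{lem:nu} and \ref{lem:tree} (d). For the second one, note that
$\EE\sum_i(1-Q_i)\lesssim qb_D$ up to a rare event, and use Lemma \ref{lem:regular} (a).

We have $(\sum_k|\nabla\pi_{ik}|)^2\le\Var_i/L^2$, so \eqref{eq:suff} gives
$\int|\nabla\bar Q_i|^2\le w^{-20}$. By the Poincar\'e and John--Nirenberg inequalities, the set
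$Z=\{\bar Q_i<1/2\}\cap D_{60}$ has area at most $C\exp(-w^{10}/C)$. This is smaller than
any fixed negative power of $W$.

Next, $Q_i\pi^-_{ik}=\pi_{ik}$ and $Q_i\Var_i^-\le\Var_i$. Hence
$|\Delta U_i^-|+\Var^-_i/L\le4\bar\nu_i$ outside $Z$. On $Z$ the left-hand side is at most
$W^C$, by Lemma \ref{lem:regular} (b). So its integral over $D_{60}$ is at most $5w^{-20}L$.
Condition (2) follows from (P2), applied to the partial sums of the $\pi^-_{ik}$. By (P1),
$U^-_i$ is within $L$ of a harmonic function on $D_{50}$. Moreover $|t_i^--U_i^-|\le2L\log d$.

Finally, suppose that $u_{ik}\le U_i^--2L$ at a point of $D_{50}$, for some
$k\in\calR(D)$. Then $u_{ik}\le U^-_i-L$ on a disc of radius $W^{-C}$, where consequently
$\bar Q_i\le1/e$. This contradicts the bound on the area of $Z$. So
$U^-_i-3L\le t_i\le t^-_i$, which gives (1).
\end{proof}

The role of the witnesses is to prevent two calm sheets from separating quickly.

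\begin{lem}\label{lem:harnack}
There is $\Lambda_1$, with $w\Lambda_0\le\Lambda_1\lesssim L$, with the following property.
If $i,j$ are calm at $D$ and $\hat u_{ij}\le t_i-\Lambda_1$ at some $z_0\in D_2$, then
$|h_i-h_j|\le\Lambda_1$ and $u_{ij}\le h_i+\Lambda_1$ on $D_{10}$.
\end{lem}

\begin{proof}
At $z_0$ we have $|u_{ik}-u_{jk}|\le1$ for $k\in\calR(D^-)$. By calmness,
$\sum_k|\pi^-_{ik}-\pi^-_{jk}|\le1/2$ on all of $D_{50}$. So at each point some $k$ has
$\pi^-_{ik},\pi^-_{jk}\ge1/2d$. The triangle inequality through $k$ gives:
\begin{equation}\label{eq:maxh}
 u_{ij}\le\max(h_i,h_j)+3\Lambda_0\quad\text{on }D_{50}.
\end{equation}
It remains to show that $f=h_j-h_i$ is bounded by $A=\Lambda_0\log^2W$ on $D(z_0,12)$. By
\eqref{eq:same}, $|f|\le2\Lambda_0$ wherever $\hat u_{ij}<t_i$, in particular at $z_0$.
Also $|f|\le W^C$ on $D_{50}$.

Suppose that $\sup_{D(z_0,r)}|f|=A$ for some $r\le12$. By \eqref{eq:maxh},
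$u_{ij}\le h_i+2A$ on this disc. If $\Lambda_1=w^cA$, Lemma \ref{lem:regular} (c) shows that
$\hat u_{ij}<t_i$, hence $|f|\le2\Lambda_0$, up to the radius $(1-1/\log W)r$. Write
$f=\mathrm{Re}\,F$, with $F$ holomorphic and $F(z_0)$ real. By the Borel--Carath\'eodory
inequality, $|F|\le C\Lambda_0\log W$ up to the radius $(1-2/\log W)r$, and $|F|\le W^C$ up to
the radius $2r$. The three circles theorem gives $|F|\le C\Lambda_0\log W<A$ up to the radius
$r$, a contradiction.
\end{proof}

\subsection{Groups}

At each node we now distribute some of the regular sheets of the sample, including all the calm
ones, into disjoint \emph{groups}. Each group $S$ carries a harmonic function $h_S$. At a node
of depth $l$, the following will hold on $D_2$:
\begin{enumerate}
\item[(G1)] $|t_i-h_S|\le2l\Lambda_0$ for $i\in S$;
\item[(G2)] $\hat u_{ij}\le h_S-2\Lambda_1$ for $i,j\in S$;
\item[(G3)] $\hat u_{ij}\ge t_i-\Theta_l$ if $i$ and $j$ lie in different groups.
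\end{enumerate}
Here $\Theta_0=0$, $\Theta_l'=\Theta_{l-1}+4\Lambda_1$ and $\Theta_l=w^c\Theta'_l$. We let
$\Lambda$ be twice the largest $\Theta_l$. As the depth is bounded, $\Lambda\lesssim L$.

There is no group at a root. At another node $D$, we start from the groups of $D^-$. For them
the three properties hold on the whole chart, with $l-1$ and $t^-_i$. We proceed in two steps.

\emph{First step.} A group with no member calm at $D$ is dissolved. The others are kept, with
their functions $h_S$. If $i$ is a calm member of $S$, then $|t_i-t^-_i|\le2\Lambda_0$ on
$D_{50}$, which gives (G1) for $i$. By (G2) and \eqref{eq:same}, all the members of $S$ have
the same $t$ and the same $t^-$. Property (G3) persists because $t_i\le t_i^-$. So the kept
groups satisfy (G1)--(G3) on $D_{50}$, even with $\Theta_{l-1}$.

\emph{Second step.} Call \emph{new} the calm sheets which are in no kept group. On the set of
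new sheets and of members of kept groups, define:
\[
 i\sim j\iff \hat u_{ij}\le t_i-\Theta'_l\ \text{ on all of }D_2 .
\]
This is an equivalence relation by \eqref{eq:same}, and a class meets at most one kept group. If
it meets one, its new sheets join that group. Otherwise the class becomes a group, with
$h_S=h_i$ for one of its members $i$. Properties (G1) and (G2) are clear.

Let us check (G3) when $i$ is new. Suppose that $\hat u_{ij}<t_i-\Theta_l$ at $z_0\in D_2$.
Let $j'=j$ if $j$ is new. Otherwise let $j'$ be a calm member of the kept group of $j$, so that
$\hat u_{jj'}\le t_j-\Lambda_1$ on $D_{50}$. In both cases Lemma \ref{lem:harnack} applies
to $i,j'$. It gives $u_{ij}\le h_i+2\Lambda_1$ on $D_{10}$. By Lemma \ref{lem:regular} (c)
and the choice of $\Theta_l$, we get $i\sim j$. So $i$ and $j$ are in the same group.

Let $m_D$ be the number of sheets which at $D$ are new or belong to a dissolved group. A
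dissolved sheet is not calm at $D$. A new sheet was either not regular or not calm at $D^-$. By
Lemmas \ref{lem:calm}, \ref{lem:regular} (a) and \ref{lem:tree} (e):
\begin{equation}\label{eq:moves}
 \sum_D\alpha_Dm_D\lesssim K_0^Cq\,(X/L+T).
\end{equation}
Let $\Phi_S$ be the function \eqref{eq:PhiS} of a group, with $h=h_S$. We abbreviate:
\[
 \mathcal E=K_0^Cq\,(X+K^CT).
\]

\begin{lem}\label{lem:glue}
One has
\[
\Big|\int\EE\Phi\,\Delta\chi-\sum_{\text{leaves }D}\alpha_D\sum_S\int\Phi_S\Delta\theta_D\Big|
\lesssim\mathcal E .
\]
\end{lem}

\begin{proof}
Let $\Phi_D$ be defined like $\Phi$, with $\calR(D)$ as the set of witnesses and the union of
the groups as the sample. Set $Z_D=\Phi_D-\sum_S\Phi_S$. It vanishes at the roots, and
$\Phi_D=\Phi$ at the leaves. By Lemma \ref{lem:tree} (b), the difference to be estimated is:
\[
 \sum_{\text{leaves}}\alpha_D\int Z_D\Delta\theta_D
 =\sum_{\text{non-roots}}\alpha_D\int(Z_D-Z_{D^-})\Delta\theta_D .
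\]
We pass from $Z_{D^-}$ to $Z_D$ one sheet at a time. We first remove the dissolved sheets, then
add the witnesses of $\calR(D)\setminus\calR(D^-)$, and then add the new sheets. Fix a point of
$D_1$ and discard the rare events.

Suppose that a sheet $i$ of a group $S$ is removed or added. For $\lambda<t_i-\Lambda$, the
$\lambda$-cluster of $i$ contains no witness and meets no other group, by (G3). So the
integrands of $\Phi_D$ and of $\Phi_S$ change by the same amount. For $\lambda>t_i+\Lambda$,
neither integral is affected, by (G1). In between, they change by $\lesssim1$. So $Z$ changes by
$\lesssim\Lambda$. (For a removed sheet this is read at $D^-$.)

Suppose that a witness $k$ is added. For each $\lambda$ it suppresses at most one cluster. Let
$i$ be the member of a kept group which minimizes $\hat u_{ik}$. A cluster which contributes to
$\Phi_D$ is suppressed only if $t_i\le\lambda<t_i^-$. So $Z$ changes by at most
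$2\Lambda_0\psi(K^2)\le K^C$.

The weighted number of added witnesses is $\lesssim K_0^CT/m\le K_0^CqT$. We conclude by
\eqref{eq:moves}, Lemma \ref{lem:tree} (c) and $\Lambda\lesssim L$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

Let $S$ be a group which has just been created or enlarged at a node $D$. Let $D'$ run over the
first descendants at which it is enlarged again or dissolved, and let $\tau$ denote the maps from
$D'$ to $D$. Define:
\[
 \theta_{D,S}=\theta_D-\sum_{D'}\frac{\alpha_{D'}}{\alpha_D}\,\tau_*\theta_{D'} .
\]
By Lemma \ref{lem:tree} (b), this is the weighted push-forward of the test functions of the leaves
which $S$ reaches unchanged. In particular $0\le\theta_{D,S}\le1$. By \eqref{eq:moves}:
\[
 G\sum_{(D,S)}\alpha_D\int|\Delta\theta_{D,S}|
 \le2L\sum_D\alpha_Dm_D\int|\Delta\theta_D|\lesssim\mathcal E .
\]
Apply Proposition \ref{prop:gain} to all the $\theta_{D,S}$ and sum. A group with more than $K^2$
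members is a rare event, by (G1) and (G2), and for it we use the remark after
\eqref{eq:PhiS}. The terms $e_i$ add up to $\lesssim qK_0^2T$. With Lemma \ref{lem:glue}
we obtain:
\begin{equation}\label{eq:sum}
 \sum_{\text{leaves}}\alpha_D\int\theta_D\sum_S\ \sum_{\{i,j\}\text{ isolated in }S}\mu_{ij}
 \ +\int\EE\Phi\,\Delta\chi\ \lesssim\ \mathcal E .
\end{equation}
The function $\EE\Phi$ is tame, nonnegative, and bounded at infinity by \eqref{eq:ends}. Near
$a\in\Sigma$ it is $f_a\log(1/|x-a|)+O(1)$, with $f_a\ge0$. By \eqref{eq:green},
$\int\EE\Phi\,\Delta\chi=\sum_af_a+O(d^{-10})$.

Say that $(i,j)$ is \emph{lonely} at a point if $i,j\in\calS$, all the other sheets counted by
$\rk^\Lambda_{ij}$ are blank, and there is a witness. If $\rk^\Lambda_{ij}\le1/q$, this has
probability at least $q^2/C$. At a leaf, a lonely pair lies in one group, by (G3), and it is
isolated there. So \eqref{eq:sum} gives:
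\begin{equation}\label{eq:diffuse}
 q^2\int\chi\sum_{\rk^\Lambda_{ij}\le1/q}\mu_{ij}\ +\sum_af_a\ \lesssim\ \mathcal E .
\end{equation}

We now consider the atoms. Up to the order of $i$ and $j$, the pairs which are lonely at
$a\in\Sigma$ are disjoint. Since $\psi(n)\ge n/2$ for $n\ge2$, we have near $a$:
\[
\Phi\ge\sum_{\text{lonely}}(U_i-u_{ij})-O(1).
\]
The slope of $U_i$ at $a$ is at most $\nu_i(\{a\})$, and $e_i\le\nu_i$. Comparing slopes and
taking expectations:
\[
 \frac{q^2}{C}\sum_{\rk^\Lambda_{ij}\le1/q}\mu_{ij}(\{a\})\le f_a+2\,\EE\sum_{i\in\calS}\nu_i(\{a\}).
\]
Together with \eqref{eq:diffuse}, \eqref{eq:neckmass} and Lemma \ref{lem:nu}, this yields:
\[
 q\int_\CC\ \sum_{\rk^\Lambda_{ij}\le1/q}\mu_{ij}\ \lesssim\ K_0^C(X+K^CT).
\]
The number $\Lambda$ does not depend on $q$. Summing over $O(\log d)$ values of $q$ from
$1/m$ to $1/m'$, with consecutive ratios at most $2$, we bound the part of $X(m',\Lambda)$
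where $\rk^\Lambda_{ij}\le m$. The remaining part is at most $X$, because
$\rk^\Lambda_{ij}\ge\rk^L_{ij}$. This proves Proposition \ref{prop:step}, and with it Theorem
\ref{theo:main}. \qed

\section{Consequences of Theorem \ref{theo:main} and examples}\label{sec:ex}

In this section we prove the corollaries stated in the introduction and we discuss the
sharpness of the theorem.

\subsection{Adjacencies and weak foci}

\begin{proof}[Proof of Corollary \ref{cor:wedge}]
The image of $\alpha(\cdot,s)$ is a rational curve $\calC$ of degree at most $q$. For any of its
singular branches at $O$ we have $a_E=\beta_0+\beta_h\le2\beta(\calC,O)$. We apply Theorem
\ref{theo:main} with $g=0$. For the deformations \eqref{eq:wedge} one has $a_F=p+q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lienard}]
Use the local coordinate $u=\sqrt{2G(x)}$ and write $F=\sum c_ju^j$. By Cherkas' criterion
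(see \cite{CL}, \cite{BZ}), the origin is a center if all the odd coefficients vanish. Otherwise
it is a weak focus of order $k$, where $c_{2k+1}$ is the first nonzero odd coefficient. In that
case $x\mapsto(G(x),F(x))$ parametrizes a branch of type $A_{2k}$ of a rational curve of
degree at most $n$. Hence $2k+1\le c_\eps n^{1+\eps}$.
\end{proof}

\subsection{Two examples and a conjecture}

\begin{ex}
For $2\le b\le a$, the curve $(y-x^a)(y-x^a+y^b)=0$ has $d=2a$ and $g\le ab$. Its two
branches at the origin are smooth, with intersection number $ab$. So
$\beta(\calC,O)=2ab\ge d+g$. Thus Theorem \ref{theo:main} is sharp up to $d^\eps$ for values
of $\beta$ ranging from $2d$ to $d^2/2$.
\end{ex}

\begin{ex}
Let $r\ge2$ and $\varphi(t)=\prod_{l=1}^r(t-l)$. Let $\calC$ be the union of the images of the
maps
\[
 t\mapsto\Big(\varphi(t),\ \varphi(t)\big(\lambda t+\textstyle\sum_l\sigma_l(t-l)^r\big)\Big),
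 \qquad\sigma\in\{0,1\}^r,
\]
where $\lambda$ is large. Then $g=0$ and $d\le2r\cdot2^r$. Each pair $(\sigma,l)$ defines a
smooth branch at the origin. These $r2^r$ branches are distinct: different values of $l$ give
different tangents, and the polynomials $(t-l)^r$ are linearly independent. If $\sigma'$ differs
from $\sigma$ only at $l$, the branches $(\sigma,l)$ and $(\sigma',l)$ have intersection number
$r+1$. Therefore:
\[
 \beta(\calC,O)\ge r(r+1)2^r\ge\frac1C\,d\log d .
\]
So no bound of the form $C(d+g)$ holds for all reduced curves. The logarithm here is the
entropy of the cube $\{0,1\}^r$.
\end{ex}

The algebraicity of the curve enters our proof mainly through Lemma \ref{lem:ode}. This leads
us to expect a purely local statement.

\begin{conj}
In every $\delta$-constant deformation of a plane branch, the log discrepancies associated with a
generic branch and with the special one satisfy $a_E\le c_\eps a_F^{1+\eps}$.
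\end{conj}

\begin{thebibliography}{ELM}

\bibitem[Bac]{Bac} M. Ba\v c\'ak, \emph{Convex analysis and optimization in Hadamard spaces},
De Gruyter, 2014.

\bibitem[Bor]{Bor} M. Borodzik, \emph{Deformations of singularities of plane curves.
Topological approach}, arXiv:0907.4129.

\bibitem[BL]{BL} M. Borodzik, C. Livingston, \emph{Semigroups, $d$-invariants and
deformations of cuspidal singular points of plane curves}, arXiv:1305.2868.

\bibitem[BZ]{BZ} M. Borodzik, H. \.Zo\l\c{a}dek, \emph{Small amplitude limit cycles for the
polynomial Li\'enard system}, J. Differential Equations 245 (2008).

\bibitem[CL]{CL} C. Christopher, S. Lynch, \emph{Small-amplitude limit cycle bifurcations for
Li\'enard systems with quadratic or cubic damping or restoring forces}, Nonlinearity 12 (1999),
1099--1112.

\bibitem[ELM]{ELM} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, \emph{Contact loci in arc spaces},
Compos. Math. 140 (2004).

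\bibitem[ESZ]{ESZ} J. Ellenberg, J. Solymosi, J. Zahl, \emph{New bounds on curve tangencies
and orthogonalities}, arXiv:1509.05821.

\bibitem[ES]{ES} A. Eremenko, M. Sodin, \emph{The value distribution of meromorphic
functions and meromorphic curves from the point of view of potential theory}, St. Petersburg
Math. J. 3 (1992).

\bibitem[FPP]{FPP} J. Fern\'andez de Bobadilla, M. Pe Pereira, P. Popescu-Pampu, \emph{On
the generalized Nash problem for smooth germs and adjacencies of curve singularities}, Adv.
Math. 320 (2017), 1269--1317.

\bibitem[GN]{GN} S. Gusein-Zade, N. Nekhoroshev, \emph{Singularities of type $A_k$ on plane
curves of a chosen degree}, Funct. Anal. Appl. 34 (2000).

\bibitem[HW]{HW} D. Haussler, E. Welzl, \emph{$\eps$-nets and simplex range queries},
Discrete Comput. Geom. 2 (1987).

\bibitem[Lov]{Lov} L. Lov\'asz, \emph{Submodular functions and convexity}, in Mathematical
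programming: the state of the art, Springer, 1983.

\bibitem[Ore]{Ore} S. Orevkov, \emph{On rational cuspidal curves. I}, Math. Ann. 324 (2002).

\bibitem[Wal]{Wal} J. B. Walsh, \emph{Continuity of envelopes of plurisubharmonic functions},
J. Math. Mech. 18 (1968).

\bibitem[Yam]{Yam} K. Yamanoi, \emph{The second main theorem for small functions and related
problems}, Acta Math. 192 (2004).

\bibitem[Zahl]{Zahl} J. Zahl, \emph{Counting higher order tangencies for plane curves},
arXiv:1807.06580.

\end{thebibliography}
\end{document}
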